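\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\smallskipamount

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Proper holomorphic mappings and analytic cycles]{The h-principle for proper holomorphic mappings and the Hodge conjecture for $q$-complete manifolds}
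\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a $q$-complete manifold of dimension $n$. We prove that for $d\le n-q$ the space of proper holomorphic maps from the ball $\BB^d$ to $Y$ is weakly homotopy equivalent to the space of proper continuous maps. In the same range of dimensions, which is optimal, we obtain an h-principle with approximation for proper maps of strongly pseudoconvex 1-convex domains into $q$-convex manifolds. As an application we settle the Hodge problem for $q$-complete manifolds posed by Forstneri\v c, Smrekar and Sukhov. For $k\ge q$, a class in $H^{2k}(Y;\ZZ)$ is represented by an analytic cycle if and only if it lifts to complex cobordism, so every class has an analytic positive multiple. For $0<k<q$ both statements fail.
\end{abstract}

\maketitle

\section{Introduction}

On a Stein manifold, subvarieties are produced by equations, and the Oka--Grauert principle controls their topology. This is how one proves that a multiple of every even-dimensional integral cohomology class is the class of an analytic cycle \cite{AH}, \cite{CG}. Both tools are lost on a $q$-complete manifold with $q>1$, which may carry no nonconstant holomorphic function. One can still try to construct subvarieties by parametrization: map a strongly pseudoconvex domain $D$ into the manifold $Y$ and push the image of $\partial D$ to infinity. The technique of gluing local sprays suits this task, since it solves $\bar\partial$-equations only on $D$.

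Write $d=\dim D$ and $n=\dim Y$. The closest earlier results are the following.
\begin{itemize}
\item Dor \cite{Dor1} and Hakim \cite{Ha} constructed proper maps into the ball of dimension $d+1$, and Dor \cite{Dor2} treated domains of holomorphy of dimension $n\ge\max\{2d,5\}$.
\item Drinovec Drnov\v sek and Forstneri\v c \cite{DF2} constructed proper maps of Stein domains $D$ into $q$-convex manifolds when $2d+q\le n+1$. They reached $d+q\le n$ if the exhaustion function of $Y$ has no critical points of index $>2(n-d)$, and they asked which continuous maps are homotopic to proper holomorphic ones.
\item Stopar \cite{St} extended the gluing technique to 1-convex domains. He obtained proper maps for $2d+q\le n+1$ under an additional hypothesis, his Condition $\mathcal E$.
\item Forstneri\v c, Smrekar and Sukhov \cite{FSS} used proper maps of balls to represent classes of a $q$-complete manifold by analytic cycles in the top degree $n+q-1$, when this number is even. They asked whether the Hodge conjecture holds, with rational coefficients, in the lower degrees.
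\end{itemize}
The restrictions in the last three results have a common cause. At a critical point of the exhaustion function the image of $\partial D$ must be moved off the stable manifold, and this is done by general position. When $2d+q>n+1$, the two sets can meet stably.

In this paper we show how to pass a critical point of any index whenever topology permits it. The stable manifold has real codimension at least $d+1$. Under a generic homotopy carrying $\partial D$ above the critical level, the points whose paths hit it therefore form a set of dimension at most $d-1$. This is the dimension of the Legendrian submanifolds of $\partial D$. Such submanifolds are peak sets, and on a peak set the boundary values of a holomorphic map can be moved at will. We obtain a parametric h-principle for proper holomorphic maps (Theorem \ref{param}), which appears to be new even for maps between balls, and the answer to the question of \cite{FSS} in every degree (Theorem \ref{hodge} and Example \ref{sharp}).

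Sec.\ \ref{sec:sprays} fixes the terminology, and Sec.\ \ref{sec:main} states the results. In Sec.\ \ref{sec:prelim} we construct two sequences of auxiliary holomorphic functions on $D$. In Sec.\ \ref{sec:gluing} we glue sprays in order to substitute such functions into a continuous family of analytic discs in $Y$. The central step, lifting the boundary along a given homotopy, occupies Sec.\ \ref{sec:lifting}. We prove the h-principles in Sec.\ \ref{sec:proper} and construct analytic cycles in Sec.\ \ref{sec:cycles}.

\section{Sprays and free maps}\label{sec:sprays}

Throughout, $D$ is a relatively compact domain with smooth strongly pseudoconvex boundary in a complex manifold of dimension $d\ge1$. Such a domain is 1-convex. Its Remmert reduction contracts a compact analytic set $E$, the \emph{exceptional set}, to finitely many points, and $D$ is Stein precisely when $E=\emptyset$.

The target $Y$ is a connected noncompact complex manifold of dimension $n$. We fix a complete Riemannian metric on $Y$ and join nearby maps by short geodesics. A smooth function is \emph{$q$-convex} if its Levi form has at least $n-q+1$ positive eigenvalues at each point. The manifold $Y$ is \emph{$q$-convex} if it has an exhaustion function $\rho$ which is $q$-convex on $\{\rho>a\}$ for some $a\in\RR$. It is \emph{$q$-complete} if one can take $a<\min\rho$.

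The letter $Q$ denotes a closed cube in $\RR^m$, $m\ge0$. We write $x=(p,z)$ for points of $Q\times\bar D$ and put $M=Q\times\partial D$. A map on $\bar D$ is of \emph{class $\cA$} if it is continuous, and holomorphic on $D$.

\begin{definition}
A \emph{family} is a continuous map $f:Q\times\bar D\to Y$ which is holomorphic in $z\in D$. A \emph{spray} with core $f$ is a continuous map $S:Q\times\bar D\times P\to Y$, holomorphic in $(z,t)\in D\times P$, with $S(\cdot,0)=f$. Here $P\subset\CC^N$ is a ball centered at $0$. The family $f$ is \emph{free} if it is the core of a spray for which $\partial_tS(x,0):\CC^N\to T_{f(x)}Y$ is surjective for all $x\in M$. A sequence of families with values in $\CC^l$ is a \emph{null sequence} if it tends to $0$ uniformly on compacts in $Q\times D$.
\end{definition}

When $Q$ is a point we speak of free maps. Constant maps are free. Every map $\bar D\to Y$ of class $\cA$ is free if $D$ is Stein \cite[Corollary 4.2]{DF1}, and more generally if the projection $D\times Y\to D$ satisfies Condition $\mathcal E$ \cite[Theorem 2.5]{St}.

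\section{The main results}\label{sec:main}

We first state the h-principle with approximation.

\begin{theorem}\label{basic}
Let $\rho$ be an exhaustion function of $Y$ which is $q$-convex on $\Omega=\{\rho>a\}$, and let $d+q\le n$. Let $f:\bar D\to Y$ be a free map and $K\subset D$ a compact set with $f(\overline{D\setminus K})\subset\Omega$. Suppose that $f|_D$ is homotopic to a proper continuous map $u:D\to Y$ through maps sending $D\setminus K$ into $\Omega$. Then $f$ can be approximated, uniformly on compacts in $D$, by proper holomorphic maps $g:D\to Y$ which are properly homotopic to $u$, send $D\setminus K$ into $\Omega$, and agree with $f$ to any given finite order along $E$.
\end{theorem}

If $Y$ is $q$-complete, we may take $\Omega=Y$. Thus a proper homotopy class contains a holomorphic map as soon as the underlying ordinary homotopy class contains a free map. In the next corollary, $d+q\le n$ replaces the condition $2d+q\le n+1$ of \cite{DF2} and \cite[Theorem 3.4]{St}.

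\begin{corollary}\label{exist}
Let $d+q\le n$.
\begin{enumerate}
\item If $Y$ is $q$-convex, then there is a proper holomorphic map $D\to Y$.
\item If $Y$ is $q$-complete and $D$ is Stein, then every map $\bar D\to Y$ of class $\cA$ is a locally uniform limit of proper holomorphic maps $D\to Y$.
\end{enumerate}
\end{corollary}

We topologize proper maps by regarding them as maps of one-point compactifications, with the compact-open topology. A continuous map from $Q$ to the space of proper maps $D\to Y$ is then the same as a proper map $Q\times D\to Y$.

\begin{theorem}\label{param}
If $Y$ is $q$-complete and $d+q\le n$, then the inclusion of the space of proper holomorphic maps $\BB^d\to Y$ into the space of proper continuous maps is a weak homotopy equivalence.
\end{theorem}

For instance, if $n>d$, the space of proper holomorphic maps $\BB^d\to\BB^n$ has the weak homotopy type of the space of continuous maps $S^{2d-1}\to S^{2n-1}$. In particular it is path connected. Homotopies of proper maps between balls, chiefly rational ones, were studied by D'Angelo and Lebl \cite{DL}.

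An \emph{analytic cycle} of codimension $k$ is a locally finite integral combination of irreducible closed subvarieties of codimension $k$. It has a fundamental class in the Borel--Moore group $H^{BM}_{2n-2k}(Y;\ZZ)\cong H^{2k}(Y;\ZZ)$, and such classes are called \emph{analytic}. The topological obstructions to analyticity found by Atiyah and Hirzebruch \cite{AH} were recast by Totaro \cite{To} in terms of complex cobordism. In codimension at least $q$ the cobordism obstruction is the only one.

\begin{theorem}\label{hodge}
Let $Y$ be $q$-complete and $q\le k<n$. A class in $H^{2k}(Y;\ZZ)$ is analytic if and only if it lies in the image of the Thom homomorphism $MU^{2k}(Y)\to H^{2k}(Y;\ZZ)$. In that case it is represented by an effective cycle.
\end{theorem}

No finiteness is assumed of the topology of $Y$.

\begin{corollary}\label{rational}
Let $Y$ be $q$-complete and $q\le k<n$.
\begin{enumerate}
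\item There is an integer $N\ge1$, depending only on $n$, such that $N\alpha$ is analytic for every $\alpha\in H^{2k}(Y;\ZZ)$. In particular, analytic classes span $H^{2k}(Y;\QQ)$ if $Y$ has finite topology.
\item If $2k\ge n+q-3$, then every class in $H^{2k}(Y;\ZZ)$ is analytic.
\end{enumerate}
\end{corollary}

For example, let $Z$ be a projective manifold and $A\subset Z$ a complete intersection of $q$ hyperplane sections, so that $Z\setminus A$ is $q$-complete. For $q=k$, every class in $H^{2k}(Z;\QQ)$, whatever its Hodge type, becomes a rational multiple of an analytic class on $Z\setminus A$. For $q=k+1$, the theorems of Remmert--Stein and Chow identify the analytic classes in $H^{2k}(Z\setminus A;\ZZ)=H^{2k}(Z;\ZZ)$ with the algebraic classes of $Z$. So the first degree not covered by Theorem \ref{hodge} already involves the classical Hodge conjecture.

\begin{example}\label{sharp}
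The bounds $k\ge q$ and $d+q\le n$ are optimal. Let $2\le q\le n$, and let $\mathbb T$ be a complex torus of dimension $q$ without proper subvarieties of positive dimension. The manifold $\mathbb T^*=\mathbb T\setminus\{0\}$ is $q$-complete \cite{GW}, and hence so is $Y=\mathbb T^*\times\CC^{n-q}$. Let $Z\subset Y$ be an irreducible subvariety of dimension $>n-q$. Its nonempty fibers over $\CC^{n-q}$ have positive dimension at each point, so they equal $\mathbb T^*$ by the Remmert--Stein theorem. Thus $Z$ is pulled back from $\CC^{n-q}$. It follows that for $0<k<q$ every analytic class vanishes, although $H^{2k}(Y;\QQ)\ne0$.

Likewise, a proper holomorphic map $\BB^d\to Y$ with $d>n-q$ would make a subvariety of $\BB^d$ into a finite branched covering of $\mathbb T^*$. The symmetric functions of the coordinates on its sheets would be bounded, hence constant, which is absurd. For $q=1$ the same argument applies to $Y=\CC^n$.
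\end{example}

\section{Preliminaries}\label{sec:prelim}

Embed the Remmert reduction of a slightly larger domain in a Euclidean space, and cut out the image of $D$ by a strongly pseudoconvex domain (cf.\ \cite[Sec.\ 4]{St}). Forn\ae ss's embedding theorem \cite{Fo}, applied to that domain, gives a smoothly bounded strongly convex domain $\Gamma\Subset\CC^L$ and a holomorphic map $\iota$ on a neighborhood of $\bar D$, which is an embedding near $\partial D$, with $\iota(D)\subset\Gamma$ and $\iota(\partial D)\subset\partial\Gamma$.

We write $|z-\zeta|$ for $|\iota(z)-\iota(\zeta)|$. For $\zeta\in\partial D$ set $\ell_\zeta(z)=\langle\iota(\zeta)-\iota(z),\mathbf n(\zeta)\rangle$, where $\mathbf n(\zeta)$ is the outer unit normal of $\Gamma$ at $\iota(\zeta)$. With positive constants $c,C$ depending only on these data, we have
\[
c|z-\zeta|^2\le\re\ell_\zeta(z)\le C|z-\zeta|^2\quad(z\in\partial D),\qquad \Lip(\ell_\zeta-\ell_{\zeta'})\le C|\zeta-\zeta'|.
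\]
On each compact subset of $D$, the functions $\re\ell_\zeta$ have a common positive lower bound.

Sums of Gaussian peak functions are a classical tool for constructing proper maps \cite{Dor1}, \cite{Ha}, and the first lemma is in the spirit of Donaldson's quantitative transversality \cite{Don}. We prove it with the Lov\'asz local lemma \cite{EL}: if each of finitely many events has probability at most $\epsilon$ and is independent of the collection of all but $\Delta\ge1$ of the others, and if $4\epsilon\Delta\le1$, then with positive probability none of them occurs.

\begin{lemma}\label{osc}
There are $c_0>0$ and a null sequence of maps $h_j:\bar D\to\CC^d$ of class $\cA$ such that $|h_j|\le1$ on $\bar D$ and $|h_j|\ge c_0$ on $\partial D$.
\end{lemma}

\begin{proof}
Fix $j$ and choose a maximal set of points $\zeta_i\in\partial D$ with mutual distances at least $j^{-1/2}$. The sets $W_i=\{z\in\partial D:|z-\zeta_i|\le j^{-1/2}\}$ cover $\partial D$. Put $s_{ik}=j^{1/2}|\zeta_i-\zeta_k|$ and $e_i=\exp(-j\ell_{\zeta_i})$. For each $i$ and $R\ge1$ there are at most $CR^{2d-1}$ indices $k$ with $s_{ik}\le R$. On $W_i$ we have
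\[
c\le|e_i|\le1,\qquad |e_k/e_i|\le Ce^{-cs_{ik}^2},\qquad \Lip(e_k/e_i)\le Cj^{1/2}s_{ik}e^{-cs_{ik}^2}.
\]
Let $a_i$ be independent random vectors, uniformly distributed in $\BB^d$, and set $H=\sum a_ie_i$. Then $|H|\le C$ on $\partial D$, and hence on $\bar D$. On each compact subset of $D$ we have $|H|\le Cj^de^{-\delta j}$ for some $\delta>0$.

Take $R$ large and independent of $j$. Set $\eta=R^{-2d}$ and $G_i=\sum_{0<s_{ik}\le R}a_ke_k/e_i$. On $W_i$,
\[
|H/e_i-a_i-G_i|\le Ce^{-cR^2}\le\eta/2,\qquad \Lip G_i\le Cj^{1/2}.
\]
Since $W_i$ is covered by $C\eta^{1-2d}$ sets of diameter $\eta j^{-1/2}$, the $\eta$-neighborhood of $G_i(W_i)$ in $\CC^d$ has volume at most $C\eta$. As $G_i$ does not involve $a_i$, the event $\min_{W_i}|a_i+G_i|<\eta$ has probability at most $CR^{-2d}$. It is independent of the collection of events whose indices $k$ satisfy $s_{ik}>2R$, and this leaves at most $CR^{2d-1}$ others. For large $R$ the local lemma gives a choice of the $a_i$ for which no event occurs. Then $|H|\ge c\eta/2$ on $\partial D$, and we take $h_j=H/C$.
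\end{proof}

The second lemma replaces the general position argument. It rests on three classical facts, in which $I=[0,1]$.
\begin{itemize}
\item[(a)] A compact subset of a complex tangential submanifold of $\partial D$ is a peak set: some function $\psi$ of class $\cA$ equals $1$ on it and has $|\psi|<1$ elsewhere. This is \cite{Ru}, applied to $\Gamma$.
\item[(b)] Every continuous map $Q\times I^{d-1}\to\partial D$ is a uniform limit of continuous maps whose restrictions to the slices $\{p\}\times I^{d-1}$ are complex tangential immersions. This is the parametric $\mathcal C^0$-dense h-principle of Gromov and Duchamp for Legendrian immersions \cite[\S16.1]{EM}. Formal solutions exist because the cube is contractible.
\item[(c)] A finite-dimensional compact metric space $Z$ has $\dim Z<d$ if $\check H^i_c(O;\ZZ)=0$ for all open $O\subset Z$ and all $i\ge d$ (Alexandroff). If $\dim Z\le d$, then every map $Z\to\RR^{d+1}$ is a uniform limit of maps omitting $0$. See \cite[Chapters VI and VIII]{HW}.
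\end{itemize}

\begin{lemma}\label{peak}
Let $\Sigma'\subset Y$ be a compact set which, in some coordinate chart, lies in a real linear subspace of codimension at least $d+1$. Let $F:M\times I\to Y$ be continuous. There are a null sequence of families $\lambda_j:Q\times\bar D\to\{\re\lambda>0\}$ and continuous maps $F_j:M\times I\to Y$ converging uniformly to $F$ such that
\[
F_j(x,t)\in\Sigma'\quad\Longrightarrow\quad\re\lambda_j(x)>j.
\]
\end{lemma}

\begin{proof}
By (b) there is a dense sequence $\Lambda_i$ in $\mathcal C(Q\times I^{d-1},\partial D)$ of maps which are complex tangential immersions on each slice. Let $P_i\subset M$ be the set of points $(p,\Lambda_i(p,s))$. By (a), each fiber of $P_i$ over $Q$ is a finite union of peak sets. If $\psi$ peaks on one of them, then $\epsilon/(1+\epsilon^2-\psi)$ has positive real part, equals $1/\epsilon$ on that set, and is $O(\epsilon)$ on compacts in $D$. Let $K_j$ be compact sets exhausting $D$. Summing such functions and using a partition of unity on $Q$, we get families $\lambda_{ij}$ with positive real part such that
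\[
\re\lambda_{ij}>j\ \text{ on }P_i,\qquad|\lambda_{ij}|<2^{-i-j}\ \text{ on }Q\times K_j.
\]
Fix $j$. The compact set $Z=\{x\in M:\re\lambda_{ij}(x)\le j\text{ for all }i\}$ misses every $P_i$. We claim that $\dim Z\le d-1$.

Put $k=m+d-1$. We first show that any map $(\pi,\gamma):I^k\to\RR^m\times\partial D$ can be approximated by maps missing $Z$. We may assume that $\pi$ is affine of rank $m$ on each $k$-simplex $\sigma$ of a triangulation. The convex set $\sigma\cap\pi^{-1}(Q)$ then embeds affinely, over $Q$, in $Q\times I^{d-1}$. On this set $\gamma$ can therefore be approximated by the maps $\Lambda_i$, and a small change of $\gamma$ there extends to a small change on $I^k$. So the maps $\gamma$ for which $(\pi,\gamma)(\sigma)$ misses $Z$ form a dense open set. Intersecting over the finitely many simplices gives the assertion.

The same approximation follows for cubes of dimension less than $k$. Hence the pair $(O,O\setminus Z)$ is $k$-connected for every open set $O\subset\RR^m\times\partial D$. By Alexander duality,
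\[
\check H^i_c(O\cap Z;\ZZ)\cong H_{m+2d-1-i}(O,O\setminus Z;\ZZ)=0\qquad(i\ge d),
\]
and (c) proves the claim.

Now $\dim(Z\times I)\le d$. By (c) and Tietze's theorem we can perturb $F$ by less than $1/j$ to a map $F_j$ such that $F_j(Z\times I)$ misses $\Sigma'$. The projection of $F_j^{-1}(\Sigma')$ to $M$ is compact and disjoint from $Z$, so it is covered by finitely many of the sets $\{\re\lambda_{ij}>j\}$. Take $\lambda_j=\sum_{i\le i_0}\lambda_{ij}$ with $i_0$ large.
\end{proof}

\section{Gluing method}\label{sec:gluing}

We use the bumping lemma \cite[Lemma 5.10.3]{F}. Given a family of open sets covering $\partial D$, there are strongly pseudoconvex domains $D_0\subset D_1\subset\dots\subset D_r=D$, with $D_0\Subset D$, such that each $D_{i+1}=D_i\cup A$ is obtained by attaching a convex bump $A$ whose closure lies in a member of the family. In particular, $A$ is strongly convex in local coordinates, and $(D_i,A)$ is a 1-convex Cartan pair \cite[Definition 5.1]{St}.

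We also use Stopar's splitting theorem for such pairs \cite[Theorem 5.2]{St}. Let $P'\Subset P$ be balls centered at $0\in\CC^N$. If a map $\gamma:\overline{D_i\cap A}\times P\to\CC^N$ of class $\cA$ is uniformly close enough to $(z,t)\mapsto t$, then
\begin{equation}\label{split}
\gamma(z,\alpha(z,t))=\beta(z,t),\qquad\|\alpha-t\|+\|\beta-t\|\le C\|\gamma-t\|,
\end{equation}
for maps $\alpha$ on $\bar D_i\times P'$ and $\beta$ on $\bar A\times P'$ of class $\cA$. They depend continuously on $\gamma$, and $\alpha-t$ vanishes to a prescribed order along $E$.

The next proposition plays the role of the approximate Riemann--Hilbert problem in the theory of analytic discs. The map $\Phi$ is only continuous in $z$.

\begin{proposition}\label{comp}
Let $0\in B_0\subset B\subset\CC^l$, where $B_0$ is compact and convex and $B$ is open and convex. Let $\Phi:Q\times\bar D\times B\to Y$ be continuous, and holomorphic in the last variable. Assume that $f=\Phi(\cdot,0)$ is a free family. Let $h_j$ be a null sequence with values in $B_0$, vanishing over a fixed neighborhood of a compact set $Q_0\subset Q$. Then there are free families $g_j$, equal to $f$ over $Q_0$ and agreeing with $f$ to a given order along $E$, such that
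\[
\sup_{x\in Q\times\bar D}\dist\bigl(g_j(x),\Phi(x,h_j(x))\bigr)\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Let $S$ be a spray showing that $f$ is free. Its parameter ball $P$ will shrink finitely many times, independently of $j$. It suffices to consider large $j$.

\emph{Step 1: thickening $\Phi$.} Choose a convex open set $B_1$ with $B_0\subset B_1\Subset B$. By Siu's theorem \cite{Siu}, the graph of $\Phi(x,\cdot)$ has a Stein neighborhood in $B\times Y$. Hence there are a finite open cover $\{O_i\}$ of $Q\times\bar D$ and Stein open sets $N_i\subset B\times Y$ such that $N_i$ contains the graph of $\Phi(x,\cdot)|_{\bar B_1}$ for $x\in\bar O_i$. The pullback of $TY$ has a holomorphic connection on each $N_i$. Averaging with a partition of unity in $x$, we obtain a holomorphic connection near each graph, depending continuously on $x$.

Let $\exp_{x,\zeta}$ be the exponential map, at $\Phi(x,\zeta)$, of its restriction to $\{\zeta\}\times Y$. Let $\Pi_{x,\zeta}:T_{f(x)}Y\to T_{\Phi(x,\zeta)}Y$ be parallel transport along the graph over the segment $[0,\zeta]$. The map
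\[
\Psi(x,\zeta,t)=\exp_{x,\zeta}\circ\,\Pi_{x,\zeta}\circ\exp_{x,0}^{-1}\bigl(S(x,t)\bigr)
\]
is continuous, is holomorphic in $(\zeta,t)$, and satisfies
\[
\Psi(x,\zeta,0)=\Phi(x,\zeta),\quad\Psi(x,0,t)=S(x,t),\quad\partial_t\Psi(x,\zeta,0)=\Pi_{x,\zeta}\,\partial_tS(x,0).
\]
Set $\Psi_j(x,t)=\Psi(x,h_j(x),t)$. Call a sequence of sprays over a subdomain of $D$ \emph{good} if its uniform distance from $\Psi_j$ tends to $0$ and it equals $S$ over $Q_0$. The constant sequence $S$ is good over any $D_0\Subset D$. We shall extend it across the bumps, which we choose so small that each bump $A$ has two properties:
\begin{itemize}
\item $Q$ is covered by finitely many open sets $Q'$ such that $\bar Q'\times\bar A$ lies in some $O_i$;
\item there are subspaces $L_p\subset\CC^N$, continuous in $p$, which $\partial_tS(p,z,0)$ maps isomorphically onto $T_{f(p,z)}Y$ for all $z\in\bar A$.
\end{itemize}

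\emph{Step 2: a good sequence over a bump $A$.} Embed $N_i$ as a closed submanifold of a Euclidean space, where it is a holomorphic neighborhood retract. Let $\psi(x,\zeta,t)$ be the image of $(\zeta,\Psi(x,\zeta,t))$ for $x\in\bar Q'\times\bar A$. The map $\psi(x,0,t)$ is holomorphic in $(z,t)$. By polynomial approximation and a partition of unity, $\psi(x,\zeta,t)-\psi(x,0,t)$ is a uniform limit, for $\zeta\in B_0$, of finite sums of terms $c(x)\zeta^\alpha t^\beta$ with $c$ smooth and $|\alpha|\ge1$.

The distance from $c\,h_j^\alpha$ to the maps of class $\cA$ on $\bar A$ tends to $0$, uniformly in $p$. (This is the tightness property of Cole and Gamelin \cite{CoGa}.) Indeed, along any sequence of parameters the forms $\bar\partial(c\,h_j^\alpha)=h_j^\alpha\,\bar\partial c$ are bounded and tend to $0$ on compacts in $A$. They have primitives $v_j$ which are bounded in the H\"older space $\mathcal C^{1/2}(\bar A)$. Every subsequence of $v_j$ has a further subsequence converging uniformly to a map $v$ of class $\cA$, and $c\,h_j^\alpha-v_j+v$ is the required approximation. A partition of unity makes the approximations continuous in $p$.

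Applying the retraction, we obtain sprays over $Q'\times\bar A$ whose distance from $\Psi_j$ tends to $0$. Now start from $\Psi_j$ and treat the sets $Q'$ in turn. Each time, lift the current map and the new spray to $N_i$ by adjoining the component $h_j$, form their convex combination with a cutoff function of $p$, and retract. This preserves holomorphy wherever it already holds. No change is needed near $Q_0$, where $\Psi_j=S$. The result is a good sequence over $A$.

\emph{Step 3: gluing.} Let $S_j'$ and $S_j''$ be good over $D_i$ and over the next bump $A$. The maps $L_p\ni l\mapsto\Psi(x,\zeta,t+l)$, for $\zeta\in B_0$ and small $t$, form a compact family of maps which are invertible near $0$. By the implicit function theorem there is a unique small $l_j(x,t)\in L_p$ with
\[
S_j'(x,t)=S_j''(x,t+l_j(x,t)),\qquad z\in\overline{D_i\cap A}.
\]
It is continuous, holomorphic in $(z,t)$, zero over $Q_0$, and tends uniformly to $0$. Split $\gamma_j=t+l_j$ as in \eqref{split}. The sprays $S_j'(x,\alpha_j(x,t))$ and $S_j''(x,\beta_j(x,t))$ agree on the overlap. Since the maps $\Psi_j$ are equicontinuous in $t$, the glued sprays form a good sequence over $D_{i+1}$, and the jets along $E$ are unchanged.

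After the last bump we have a good sequence over $D$. Its cores $g_j$ are free for large $j$ by the Cauchy estimates.
\end{proof}

\begin{remark}\label{ballfree}
A family $f$ on $Q\times\bar\BB^d$ which extends as a family to a larger ball is free. Apply Step 1 to the graphs of the maps $f(p,\cdot)$, trivialize the bundle $T_{f(p,0)}Y$ over $Q$, and take the spray $\exp_{p,z}(\Pi_{p,z}t)$.
\end{remark}

\section{Lifting the boundary}\label{sec:lifting}

Let $\rho$ be an exhaustion function of $Y$ whose Levi form has at least $d+1$ positive eigenvalues on $\{\rho>a\}$. After a small perturbation which leaves this set unchanged, $\rho$ is a Morse function on it, has distinct critical values, and is a quadratic polynomial in suitable holomorphic coordinates near each critical point.

Attach an outer collar $T=\partial D\times I$ to $\bar D$ along $\partial D\times\{0\}$. A continuous map $u:Q\times(\bar D\cup T)\to Y$ is a pair $(f,F)$, where $f$ is defined on $Q\times\bar D$ and $F:M\times I\to Y$ is a homotopy starting at $f|_M$. We call $F$ the \emph{tail} of $u$.

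\begin{proposition}\label{lift}
Let $b>a$, and let $K\subset D$ and $Q_0\subset Q$ be compact. Let $u=(f,F)$, where $f$ is a free family, and assume that
\begin{equation}\label{levels}
\rho\circ u>a\ \text{ off }Q\times\mathring K,\qquad\rho\circ u>b\ \text{ on }(M\times\{1\})\cup(Q_0\times T).
\end{equation}
Then $u$ is homotopic to a pair $(\tilde f,\tilde F)$ such that $\tilde f$ is a free family, $\tilde f$ agrees with $f$ to a given order along $E$, and $\rho\circ\tilde F>b$. The homotopy satisfies \eqref{levels}, is fixed on $M\times\{1\}$ and over $Q_0$, and is as small as desired on $Q\times K$.
\end{proposition}

\begin{proof}
Condition \eqref{levels} persists if we increase $b$ slightly and replace $Q_0$ by a compact neighborhood. It therefore suffices to achieve $\rho\circ\tilde F>b'$ for a given regular value $b'<b$. Moreover, over $Q_0$ we only need to keep $f$ fixed, since the motion of the tail can afterwards be cut off in the added part of $Q_0$. Call a pair \emph{admissible} if its first member is free, has the required jets, and the pair is joined to $u$ by such a homotopy. We write $(f,F)$ for the current admissible pair.

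\emph{The basic move.} Choose a continuous function $\mu:Q\to I$ vanishing near $Q_0$, such that $\rho\circ F>b$ over the closure of $\{\mu<1\}$. Let $\Phi$ be as in Proposition \ref{comp}, with $\Phi(\cdot,0)=f$ and $\rho\circ\Phi>a$ on $M\times B_0$. Let $h_j$ be a null sequence with values in $B_0$. Applied to $\mu h_j$, the proposition gives families $g_j$. The homotopy $\Phi(\cdot,t\mu h_j)$, followed by short geodesics, leads from $f$ to $g_j$. For large $j$ it stays in $\{\rho>a\}$ on a fixed neighborhood of $M$ and is arbitrarily small elsewhere. Running its restriction to $M$ backwards and then following $F$ gives the \emph{dragged tail}, with which $g_j$ is admissible.

\medskip
\noindent\emph{The non-critical case.} (For a single map on a Stein domain, compare \cite{DF2}.) Let $\tau$ be an exhaustion function and let $c<c'$ satisfy
\[
\{\tau>c\}\subset\{\rho>a\},\qquad\{\tau\le c'\}\subset\{\rho<b\}.
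\]
Assume that on $\{c<\tau\le c'\}$ the function $\tau$ is smooth, has no critical points, and has at least $d+1$ positive Levi eigenvalues. We claim that if some admissible pair has its tail in $\{\tau>c\}$, then another has its tail in $\{\tau>c'\}$.

Take $c<c_1<\min\tau\circ F$ and $c_2$ slightly larger than $c'$. Near any point of the compact set $Z=\{c_1\le\tau\le c_2\}$ there is a continuous family of $d$-dimensional subspaces of $\ker\partial\tau(y)$ on which the Levi form is positive. Bending them by a quadratic term which cancels the holomorphic Hessian of $\tau$, and rescaling, we get holomorphic maps $\varphi_y:2\BB^d\to Y$, continuous in $y$, with
\[
\varphi_y(0)=y,\qquad\tau(\varphi_y(\zeta))\ge\tau(y)+\kappa|\zeta|^2\qquad(\kappa>0).
\]
Choose finitely many such families $\varphi^i_y$. Choose cutoff functions $\chi_i$, supported in their domains and in $\{\rho<b\}$, such that the interiors of the sets $\{\chi_i=1\}$ cover $Z$.

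A \emph{round} consists of one basic move for each $i$, using the sequence of Lemma \ref{osc} and
\[
\Phi(x,\zeta)=\varphi^i_{f(x)}\bigl(\eta\,\chi_i(f(x))\,\zeta\bigr).
\]
This is understood as $f(x)$ where $\chi_i(f(x))=0$, which includes the boundary points with $\mu<1$. Fix $\eta>0$, independently of $f$, so small that the total displacement in a round is less than a Lebesgue number of the cover. A boundary value which starts in $Z$ then stays in one set $\{\chi_i=1\}$ throughout the round, so it gains at least $\kappa\eta^2c_0^2$ in $\tau$. No boundary value loses anything. Both statements hold up to errors which can be made arbitrarily small.

After finitely many rounds we have $\tau\circ f>c'$ on $M$, with the tail still in $\{\tau>c\}$. For $c''$ slightly larger than $c'$, the gradient flow retracts $\{\tau>c\}$ onto $\{\tau\ge c''\}$. It deforms the tail, with fixed ends, as required.

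\medskip
\noindent\emph{The critical case.} Consider a critical value in $(a,b')$, normalized to be $0$. By the non-critical case we may assume that the tail can be lifted above any negative level. We must lift it above $0$.

In local holomorphic coordinates there is a real splitting $\CC^n=V\oplus V'$ with $\rho(v+v')=\|v'\|^2-\|v\|^2$ for suitable Euclidean norms. The Levi form is negative definite on $V\cap iV$, so this subspace has complex codimension $r\ge d+1$. After a complex linear change of coordinates,
\begin{equation}\label{stable}
V=\RR^k\times\{0\}^{r-k}\times\CC^{n-r},\qquad0\le k\le r.
\end{equation}
Let $U\Subset\{\rho<b\}$ be a small coordinate ball centered at the critical point.

\emph{Step 1: reduction to avoiding the stable disc.} We modify $\rho$ as in \cite[Lemma 3.1]{DF2}. Fix a small $\eta>0$. Since $\int_0^1dt/t=\infty$, there is a smooth concave function $\kappa$ on $[0,\infty)$ with $\kappa'=1$ near $0$, $\kappa=0$ on $[1,\infty)$, and $-2t\kappa''(t)\le\eta$. For small $s>0$ put
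\[
\kappa_s(t)=s\kappa(t/s),\qquad[0,t_0]=\{\kappa_s'=1\},\qquad t_1=-\kappa_s(0),
\]
so that $0<t_0\le t_1\le s$. Let $\beta$ be a cutoff function on $V'$ with small support, equal to $1$ near $0$. Define
\[
\tau=\rho+\beta(v')\kappa_s(\|v\|^2),\qquad\Sigma=\{v\in V:\|v\|^2\le t_0\},\qquad G=\{\rho>-t_0\}.
\]
Then $\tau=\rho$ off $U$, and $\rho-s\le\tau\le\rho$.

The function $\kappa_s(\|v\|^2)+\eta\|v\|^2$ is convex, and the terms in the Hessian of $\tau$ involving derivatives of $\beta$ are $O(\sqrt s)$. So for small $\eta$ and $s$, the function $\tau$ has at least $d+1$ positive Levi eigenvalues on $U$. Differentiation in $v'$ shows that its critical points in $U$ lie in $V$. They therefore form the disc $\Sigma$, where $\tau=-t_1$.

On $U$ we have $\tau\ge\|v'\|^2-t_1$ if $\|v\|^2\le t_0$, and $\tau\ge\rho+t_0-t_1$ otherwise. Hence $G\setminus\Sigma\subset\{\tau>-t_1\}$. If the tail lies in $G\setminus\Sigma$, the non-critical case for $\tau$ lifts it into $\{\tau>0\}\subset\{\rho>0\}$. It remains to pass from an admissible pair $(f,F)$ with tail in $G$ to one with tail in $G\setminus\Sigma$.

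\emph{Step 2: analytic balls touching $V$ only at the center.} Let $V^\perp\subset\CC^r$ be the real orthogonal complement of $V$ for the standard Hermitian product. For a unit vector $\nu\in V^\perp$ and $\xi\in\CC^r$ with $\langle\xi,\nu\rangle=0$, put
\[
\varphi(\nu,\xi)=\xi+\mathfrak q(\xi)\nu,\qquad\mathfrak q(\xi)=\xi_1^2+\dots+\xi_k^2.
\]
We claim that
\begin{equation}\label{avoid}
t\nu+\varphi(\nu,\xi)\notin V\qquad\text{if }t\ge0,\ |\xi|\le\tfrac14,\ (t,\xi)\ne(0,0).
\end{equation}
If this vector lies in $V$, its real inner product with $\nu$ gives $t+\re\mathfrak q(\xi)=0$. Then $\dist(\xi,V)\le|\mathfrak q(\xi)|\le|\xi|/4$, and so
\[
\re\mathfrak q(\xi)\ge|\xi|^2-2\dist(\xi,V)^2\ge\tfrac78|\xi|^2.
\]
This forces $t=0$ and $\xi=0$.

Let $e_1$ be the first basis vector and put $\Sigma'=\bar U\cap(V+\RR e_1)$. The subspace $V+\RR e_1$ has real codimension $2r-\max\{k,1\}\ge d+1$. Each $y\in U\setminus\Sigma'$ lies in $V+(0,\infty)\nu(y)$ for a unique unit vector $\nu(y)\in V^\perp$, and $\nu(y)\ne e_1$. The punctured sphere $S^{2r-1}\setminus\{e_1\}$ is contractible. So there are complex linear isometries $A(\nu)$ from $\CC^d$ into the Hermitian complement of $\nu$ in $\CC^r$, continuous in $\nu\ne e_1$.

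Let $L\subset G$ be a compact neighborhood of the image of $F$. Choose a continuous function $\chi\ge0$ with compact support in $U\cap G$ which is positive on $L\cap\Sigma$. Scale it so that the closed $2\max\chi$-neighborhood of $\supp\chi$ lies in $U\cap G$. Let $L'$ consist of $L\cap\{\chi=0\}$ and of all points $y+\chi(y)\varphi(\nu,\xi)$ with
\[
y\in L\cap\supp\chi,\qquad y\in V+[0,\infty)\nu,\qquad c_0/4\le|\xi|\le1/4.
\]
By \eqref{avoid}, $L'$ is a compact subset of $G\setminus\Sigma$. Fix $\delta>0$, small in terms of $F$, $L$, $\chi$ and $L'$.

\emph{Step 3: moving the boundary along the tail near a peak set.} Extend $F$ to a homotopy on $Q\times\bar D$ starting at $f$. Embed $Y$ real analytically in a Euclidean space. Replace $F(x,\cdot)$ by a Bernstein polynomial of high degree, and compose with the complexification of a real analytic retraction onto $Y$. This gives a map $\Phi(x,\zeta)$ with $\Phi(\cdot,0)=f$, holomorphic for $\zeta$ in a convex neighborhood of $I\subset\CC$, and uniformly close to $F(x,\re\zeta)$ for $\zeta$ in a thin closed lens $B_0$ with vertices $0$ and $1$.

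Let $\omega$ map the right half-plane conformally onto the interior of $B_0$, with $\omega(0)=0$ and $\omega(\infty)=1$. Take $\lambda_j$ and $F_j$ from Lemma \ref{peak}, and perform the basic move with $h_j=\omega\circ\lambda_j$. On $M$ set
\[
\vartheta=\mu\re h_j,\qquad F'(x,t)=F_j\bigl(x,\vartheta(x)+t(1-\vartheta(x))\bigr).
\]
For large $j$ the map $F'$ misses $\Sigma'$. Indeed, suppose that $F'(x,t)\in\Sigma'$. Since $\Sigma'$ is a compact subset of $\{\rho<b\}$, we have $\mu(p)=1$. Lemma \ref{peak} gives $\re\lambda_j(x)>j$, so $\vartheta(x)$ is close to $1$. Then $F'(x,t)$ is close to $F(x,1)\in\{\rho>b\}$, a contradiction.

Up to an error as small as we wish, the dragged tail at $x$ follows $F(x,\cdot)$ from time $\vartheta(x)$ back to $0$ and then forward to $1$. Cancel the backtracking, and put $w=F'(\cdot,0)$. We may then replace the tail by the geodesic from $g_j$ to $w$, followed by $F'$ and by the short geodesic from $F_j(\cdot,1)$ to $F(\cdot,1)$. The whole deformation takes place close to $F(\{x\}\times I)$.

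Renaming $g_j$ as $f$, we have an admissible pair whose tail consists of a geodesic of length less than $\delta$ from $f|_M$ to a map $w:M\to L\setminus\Sigma'$, followed by a homotopy in $G\setminus\Sigma'$.

\emph{Step 4: pushing the boundary off the stable disc.} For $x\in M$ and $\zeta\in2\BB^d$ put
\[
\Theta(x,\zeta)=\chi(w(x))\,\varphi\bigl(\nu,A(\nu)\zeta/4\bigr),\qquad\nu=\nu(w(x)),
\]
with $\Theta=0$ where $w(x)\notin\supp\chi$. In particular, $\Theta=0$ for parameters whose tail lies in $\{\rho>b\}$. Extend $\Theta$ to $Q\times\bar D$ by a cutoff in a thin inner collar. Perform the basic move with $\Phi=f+\Theta$, where the sum is taken in $U$, and with the sequence $h_j$ of Lemma \ref{osc}. On $M$ consider
\[
f_t=f+\Theta(\cdot,th_j),\qquad w_t=w+\Theta(\cdot,th_j).
\]
These maps are $O(\delta)$-close. By \eqref{avoid}, every $w_t$ takes values in $G\setminus\Sigma$. Since $|h_j|\ge c_0$, we have $w_1(M)\subset L'$.

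The dragged tail begins by running from $g_j$ to $f_1$, back to $f_0$, and on to $w_0$. The geodesics from $f_t$ to $w_t$ deform this part, within $G$, to the path running from $g_j$ to $f_1$, on to $w_1$, and back to $w_0$. Its first two segments stay within $O(\delta)$ of $L'$, and hence in $G\setminus\Sigma$. So the new tail lies in $G\setminus\Sigma$, which completes the critical case.

Only finitely many critical values lie between $\min\rho\circ F$ and $b'$. Alternating the two cases proves the proposition.
\end{proof}

\section{Proper holomorphic maps}\label{sec:proper}

\begin{proof}[Proof of Theorem \ref{basic}]
Let $D^+=\bar D\cup(\partial D\times[0,\infty))$, and let $\sigma_0:D\to D^+$ be a homeomorphism which stretches a collar. Deform $u$ to $f$ on a large compact subdomain by the given homotopy, and then expand this subdomain to $\bar D$, recording the motion of the boundary in the collar. This gives a proper map $v_0:D^+\to Y$ such that $v_0|_{\bar D}=f$, $\rho\circ v_0>a$ off $\mathring K$, and $v_0\circ\sigma_0$ is properly homotopic to $u$.

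Choose $a=a_0<a_1<\dots\to\infty$ and a large compact set $K_0\supset K$ in $D$. Suppose that $v_i$ is proper and free on $\bar D$, and that $\rho\circ v_i>a_i$ off $\mathring K_i$. Apply Proposition \ref{lift} to a sufficiently long finite part of the tail, with levels $a_i$ and $a_{i+1}$. We get a compactly supported homotopy $v_t$, $i\le t\le i+1$, which is small on $K_i$ and has $\rho\circ v_t>a_i$ off $\mathring K_i$. The map $v_{i+1}$ satisfies the induction hypothesis for every sufficiently large compact set $K_{i+1}\subset D$. We let these sets exhaust $D$.

If the approximations improve fast enough, then $v_t$ converges locally uniformly on $D$ to a holomorphic map $g$. It is close to $f$ on $K_0$, has the required jets, and sends $D\setminus K$ into $\Omega$. We can also ensure that
\begin{equation}\label{high}
\rho\circ v_t>a_i-1\quad\text{off }K_i,\qquad t\ge i.
\end{equation}
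Choose collar stretchings $\sigma_t:D\to D^+$, continuous in $t$, which are the identity on $K_i$ for $t\ge i\ge1$. By \eqref{high}, the maps $v_t\circ\sigma_t$, completed by $g$ at $t=\infty$, form a proper homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{param}]
Let $u:Q\times\BB^d\to Y$ be proper, and holomorphic in $z$ for $p\in\partial Q$. We must deform it properly, relative to $\partial Q$, to a map which is holomorphic in $z$ for all $p$. Reparametrizing $Q$, we may assume that $u$ is holomorphic in $z$ over a neighborhood of $\partial Q$. Choose a continuous function $r:Q\to I$ supported in that neighborhood, with $r^{-1}(1)=\partial Q$. Identify $D^+$ with $\CC^d$. For $p\in\mathring Q$ put $v_0(p,z)=u(p,\theta_p(z))$, where
\[
\theta_p(z)=r(p)z\quad(|z|\le1),\qquad\theta_p(z)=\Bigl(1-\frac{1-r(p)}{|z|}\Bigr)\frac z{|z|}\quad(|z|\ge1).
\]
The map $v_0$ is holomorphic in $z\in\BB^d$ and extends continuously by $u$ to $\partial Q\times\BB^d$. Its restriction to $\mathring Q\times\{|z|\ge1\}$ is proper.

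Run the preceding induction with $a_0<\min\rho$. In step $i$, choose a cube $Q_i\subset\mathring Q$ so large that the tails over the complement of its interior already lie in $\{\rho>a_{i+1}\}$. A slight dilation in $z$, suitably cut off, makes the family free over $Q_i$ by Remark \ref{ballfree}. Apply Proposition \ref{lift} to the pair $(Q_i,\partial Q_i)$. Every step has compact support in $\mathring Q\times\CC^d$. As $u$ is proper, the sets $K_i$ can be chosen independently of $p$. By \eqref{high}, the limit $g:Q\times\BB^d\to Y$ is proper. It is holomorphic in $z$ and equals $u$ over $\partial Q$.

Take the maps $\sigma_t$ radial, with $|\sigma_t(z)|\ge|z|$, and let $\psi\ge0$ be an exhaustion function of $\mathring Q$. Then $|\theta_p(\sigma_{t+\psi(p)}(z))|\to1$ as $|z|\to1$, uniformly in $p$ and in bounded $t$. Together with \eqref{high}, this shows that $v_t(p,\sigma_{t+\psi(p)}(z))$, extended by $u$ over $\partial Q$, is a proper homotopy ending at $g$. Its initial map is $u(p,\theta_p(\sigma_{\psi(p)}(z)))$. Linear interpolation between the radial maps $\theta_p\circ\sigma_{\psi(p)}$ and the identity joins it properly to $u$.
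\end{proof}

The remaining results use an elementary topological fact.

\begin{lemma}\label{escape}
Let $Y$ be $q$-complete and $d+q\le n$. Every proper map from a locally finite simplicial complex $\Lambda$ of dimension at most $d$ to $Y$ extends to a proper map $\Lambda\times[0,\infty)\to Y$.
\end{lemma}

\begin{proof}
By \eqref{stable}, the Morse indices of $-\rho$ are at least $d+1$. Choose regular values $c_0<c_1<\dots\to\infty$ with $c_0<\min\rho$. The pairs $(\{\rho>c_i\},\{\rho>c_{i+1}\})$ are $d$-connected. A proper map $\Lambda\to Y$ with image in $\{\rho>c_i\}$ sends all but finitely many simplices into $\{\rho>c_{i+1}\}$. A compactly supported homotopy in $\{\rho>c_i\}$ moves the remaining ones there. Concatenate these homotopies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
Let $\psi\ge0$ be an exhaustion function of $D$. For (1), take a proper ray $\gamma:[0,\infty)\to Y$ lying in $\Omega$, and apply Theorem \ref{basic} to the constant map $f=\gamma(0)$ and to $u=\gamma\circ\psi$. For (2), recall that $\bar D$ has the homotopy type of a finite complex of dimension at most $d$. By Lemma \ref{escape}, the given map extends to a proper map $H:\bar D\times[0,\infty)\to Y$. Apply Theorem \ref{basic} with $u(z)=H(z,\psi(z))$.
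\end{proof}

\section{Analytic cycles}\label{sec:cycles}

In this section $Y$ is $q$-complete, $\rho>0$, and $1\le d\le n-q$. Source manifolds may be disconnected. We call a Stein manifold of dimension $d$ \emph{subcritical} if it has a Morse exhaustion function, not necessarily plurisubharmonic, with all indices less than $d$.

We need two results of Eliashberg \cite{El} and of Forstneri\v c and Slapar \cite[Lemma 3.1, Theorem 4.1, Lemma 5.1 and Sec.\ 6]{FS}. Since only handles of index less than $d$ occur, they hold also for $d=2$.
\begin{itemize}
\item[(d)] An almost complex $2d$-manifold which has a Morse exhaustion function with all indices less than $d$ admits a Stein structure inducing the same orientation.
\item[(e)] Let $D$ be a strongly pseudoconvex domain in a Stein manifold $X$ of dimension $d$, and let $u:X\to Y$ be continuous and holomorphic near $\bar D$. After a slight enlargement of $D$, any embedded disc of dimension less than $d$ attached transversely to $D$ is isotopic to an attached disc $\Delta$ with the following properties. The map $u$ is a uniform limit on $\bar D\cup\Delta$ of maps holomorphic near this set, and $\bar D\cup\Delta$ is the core of arbitrarily thin strongly pseudoconvex handlebodies.
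\end{itemize}

\begin{lemma}\label{subcrit}
Let $W$ be a stably complex manifold of real dimension $2d$ and $u:W\to Y$ a proper map. There are a subcritical Stein manifold $X$ of dimension $d$ and a proper continuous map $u':X\to Y$ with $u'_*[X]=u_*[W]$ in Borel--Moore homology.
\end{lemma}

\begin{proof}
Triangulate $W$ and take the associated locally finite handle decomposition. Let $\Lambda$ be the $d$-skeleton, $N$ the union of the closed handles of index at most $d$, and $X=W\setminus N$. Read upside down, the remaining handles have index less than $d$, and each is attached to finitely many of lower index. Attaching them one at a time gives a Morse exhaustion function of $X$ with indices less than $d$. In particular $TX$ is in the stable range, so the stable complex structure comes from an almost complex structure. By (d), $X$ has a Stein structure with the given orientation.

Choose a map $\pi:W\to W$, properly homotopic to the identity, which sends a closed neighborhood $N'$ of $N$ into $\Lambda$. By Lemma \ref{escape}, $u|_\Lambda$ extends to a proper map $H:\Lambda\times[0,\infty)\to Y$. The manifold
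\[
\mathcal W=(W\times I)\setminus(N\times\{1\})
\]
is an oriented cobordism from $W$ to $X$. Let $\psi\ge0$ be a continuous function on $\mathcal W$ which vanishes on $W\times\{0\}$ and off $\mathring N'\times I$, and tends to $\infty$ at $N\times\{1\}$. Send $(w,t)$ to $H(\pi(w),\psi(w,t))$ if $w\in N'$, and to $u(\pi(w))$ otherwise. This is a proper map $\mathcal W\to Y$. Its restriction to $X$ is the required map $u'$.
\end{proof}

\begin{proposition}\label{soft}
Let $X$ be a subcritical Stein manifold of dimension $d$ and $u:X\to Y$ a proper continuous map. There is a complex structure on $X$, inducing the same orientation and exhausted by Stein domains, for which $u$ is properly homotopic to a holomorphic map.
\end{proposition}

\begin{proof}
Exhaust $X$ by regular sublevel sets $\emptyset=D_0\Subset D_1\Subset\cdots$ of the Morse function, chosen so that $\rho\circ u>i$ off $D_i$. Let $D_i'\Subset D_{i+1}$ be $D_i$ with a small outer collar. Starting from the given data, we construct Stein structures $J_i$ on $X$ and maps $u_i:X\to Y$ such that
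\begin{itemize}
\item $D_i$ is strongly pseudoconvex and $u_i$ is holomorphic on $D_i$, both with respect to $J_i$;
\item $u_i=u$ off $D_i'$, and $\rho\circ u_i>i$ off $D_i$.
\end{itemize}

Suppose that $J_i$ and $u_i$ are given. Maps of class $\cA$ on a strongly pseudoconvex Stein domain are uniform limits of maps holomorphic near its closure \cite[Theorem 1.2]{DF1}. So we can apply (e) successively to the handles of $D_{i+1}\setminus D_i$, using small balls for those of index $0$. This yields a diffeotopy $\theta_t$ with compact support in $D_{i+1}'\setminus\bar D_i$, and a map $u'$ which is uniformly close to $u_i$ and equal to it off $D_{i+1}'$. The domain $\theta_1(D_{i+1})$ is strongly pseudoconvex, and $u'$ is holomorphic on it.

Set $J_{i+1}=\theta_1^*J_i$. The map $u'\circ\theta_1$ is $J_{i+1}$-holomorphic on $D_{i+1}$. It is joined to $u_i$ by a homotopy which is small on $\bar D_i$ and sends the complement of $D_i$ into $\{\rho>i\}$. Apply Proposition \ref{lift} to this map on each component of $D_{i+1}$, with
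\[
K=\bar D_i,\qquad T=\overline{D_{i+1}'}\setminus D_{i+1},\qquad a=i,\qquad b=i+1.
\]
The result is $u_{i+1}$.

Since $J_{i+1}=J_i$ on $D_i$, the structures stabilize to a complex structure on $X$ in which every $D_i$ is Stein. Let $u_t$, $t\ge0$, be the concatenation of the homotopies. If the approximations improve fast enough, then $u_t$ converges locally uniformly to a holomorphic map, and $\rho\circ u_t>i-1$ off $D_i$ for $t\ge i$. The homotopy is therefore proper up to and including $t=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
Put $d=n-k$, so that $1\le d\le n-q$. By Quillen \cite{Qu}, the elements of $MU^{2k}(Y)$ are represented by proper maps $u:W\to Y$ from stably complex manifolds of real dimension $2d$, and the Thom homomorphism sends such a map to $u_*[W]$. Resolving the singularities of the components of an analytic cycle gives a representative of this kind. This proves necessity.

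Conversely, let $\alpha=u_*[W]$. Lemma \ref{subcrit} and Proposition \ref{soft} give a complex manifold $X$ of dimension $d$ and a proper holomorphic map $g:X\to Y$ with $g_*[X]=\alpha$. Since $X$ is exhausted by Stein domains, $g$ is finite. By Remmert's theorem, the images of the components of $X$ form a locally finite family of irreducible subvarieties of dimension $d$. Counted with the degrees of $g$, they form an effective cycle with class $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
Every $\alpha$ is pulled back from the fundamental class on the $2n$-skeleton of $K(\ZZ,2k)$, which we may take to be a finite complex. On a finite complex the Thom homomorphism is rationally surjective, so a fixed positive multiple of the fundamental class lifts to $MU$. This proves (1).

The obstructions to lifting $\alpha$ itself lie in the groups $H^{2k+1+i}(Y;\pi_iMU)$ with $i\ge2$. The manifold $Y$ has the homotopy type of a complex of dimension at most $n+q-1$, so these groups vanish when $2k\ge n+q-3$. This proves (2).
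\end{proof}

\end{document}
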